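# Stefan problem with surface tension and space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions, in space dimensions 2 and 3, of the Stefan problem with surface tension and kinetic undercooling
$$\partial_t\big(u-\ell\,\mathbf 1_{\rm solid}\big)=\Delta u+\xi,\qquad V=H-u\ \text{ on the interface},$$
where $\xi$ is space-time white noise and the interface is a periodic graph. The temperature $u$ is a distribution that must be evaluated on an unknown surface. The solutions with mollified noise converge in law up to blow-up, with no counterterm, to a limit that solves the problem and does not depend on the mollifier. The proof slides the noise along with the interface, scale by scale.

## 1 Introduction

Regularity structures [H] and paracontrolled calculus [GIP] give a meaning to many parabolic equations driven by white noise, and the works [OW, FG, BDH, GH] brought quasilinear equations within their reach. Those equations are posed on a domain known in advance. We consider here a free boundary problem. Let $d\in\{2,3\}$, and let a solid occupy the region $\{y<h(t,x)\}$ of the cylinder $\mathbb T^{d-1}\times\mathbb R$. The temperature $u$ and the height $h$ solve
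$$\partial_t\big(u-\ell\,\mathbf 1_{y<h}\big)=\Delta u+\xi,\qquad V=H-u\ \text{ on }\{y=h\},\tag{1}$$
where $\ell$ is the latent heat and, with $W(p)=\sqrt{1+|p|^2}$,
$$V=\partial_th/W(\nabla h),\qquad H=\nabla\cdot\big(\nabla h/W(\nabla h)\big).$$

Without noise, local well-posedness is due to Chen and Reitich [CR]. Stochastic Stefan problems with a sharp interface have been studied mainly on the line, where the interface is a point. The noise is coloured in [KZS, KM]. It is white in the works of Zheng and Sowers [ZS] and Hambly and Kalsi [HK1, HK2], where it is damped at the interface or the interface law is averaged. In higher dimension, Barbu and Da Prato [BD] solve the enthalpy formulation, without surface tension and with a correlated noise. For curvature flows, Xu and Zhou [XZ] treat a forcing that is white in time and smooth in space. Gerasimovičs, Hairer and Matetski [GHM] evaluate a smooth random environment on a curve, in a regime that leads to the KPZ equation. In all these works the field that acts on the interface is a function of space. To our knowledge, no meaning has been given to a Stefan problem with space-time white noise in dimension $d\ge2$, where this fails.

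When $d=3$ the temperature has regularity just below $-\frac12$, and $\nabla h$ just below $\frac12$. Neither the trace of $u$ nor the product defining $V$ makes classical sense. Power counting makes $d=4$ critical, so we cover all the singular subcritical dimensions.

A *mollifier* is an even $\rho\in C_c^\infty(\mathbb R^d)$ with integral 1, and $\rho_\epsilon=\epsilon^{-d}\rho(\cdot/\epsilon)$. Let $h^\epsilon$ be the maximal solution of (1) with $\xi$ replaced by its spatial mollification $\rho_\epsilon*\xi$. The spaces $C^\sigma_T$ and the smoothing operators $S_k$ are defined below. Set
$$\tau_L(h)=L\wedge\inf\big\{T\ge0:\|h\|_{1+\alpha,T}\ge L\big\}.$$

**Theorem 1.** *Let $d\in\{2,3\}$, $\ell\in\mathbb R$ and $\alpha\in(\frac13,\frac12)$. Let $h_0\in C^2(\mathbb T^{d-1})$, and let $u_0$ be bounded and Lipschitz. Some filtered probability space carries a space-time white noise $\xi$ and an adapted process $(u,h)$ started from $(u_0,h_0)$, defined up to a stopping time $\tau>0$. The norm $\|h\|_{1+\alpha,T}$ is finite for $T<\tau$, and it blows up at $\tau$ if $\tau<\infty$. Moreover:*

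*(i) For every mollifier, and all $L>\|h_0\|_{1+\alpha}$ outside a countable set,*
$$\big(\xi,\ \tau_L(h^\epsilon),\ h^\epsilon(\cdot\wedge\tau_L(h^\epsilon))\big)\longrightarrow\big(\xi,\ \tau_L(h),\ h(\cdot\wedge\tau_L(h))\big)$$
*in law in $\mathcal D'\times\mathbb R_+\times C_L^{1+\alpha}$, as $\epsilon\to0$.*

*(ii) The first equation of (1) holds on $(0,\tau)$ in the sense of distributions. For every $L$, the limits*
$$u|_\Gamma=\lim_{\eta\to0}(\rho_\eta*u)\big(t,x,h(t,x)\big),\qquad V=\lim_{k\to\infty}\frac{\partial_tS_kh}{W(\nabla S_kh)}$$
*exist in probability in $C^{\alpha-1}_{\tau_L(h)}$, and $V=H-u|_\Gamma$ on $(0,\tau)$.*

There is no smallness assumption. Uniqueness means here that all mollifiers give the same limit law. We do not prove that $h$ is a function of $\xi$.

Part (i) uses only the smoothness and ellipticity of the coefficients in (3) below, so it also covers anisotropic surface tensions and mobilities.

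Adapted translations of white noise are a standard way to fix a moving point on the line, see [HK2]. We use one translation for each cell of each dyadic scale. Several analytic devices are borrowed:

- reference functions that depend on a frozen parameter, from Otto and Weber [OW];
- a nonlinear paraproduct, from Furlan and Gubinelli [FG];
- the replacement of a rough diffusion coefficient by a regularised one, with the difference treated as a source, from Bailleul, Debussche and Hofmanová [BDH].

Section 2 sets up the moving frame and proves Theorem 1 in four steps. The elementary tools are in the Appendix.

**Notations.**

- We set $n=d-1$, $z=(t,x)$ and $|z|=|t|^{1/2}+|x|$. We write $\nabla$ for the gradient in $x$, $\partial^m$ for a derivative of parabolic order $|m|$, and $\mathsf D$ for any of $\partial_t,\ \partial_{x_i}\partial_{x_k}$. Functions of $z$ live on $(-\infty,T]\times\mathbb R^n$ and are 1-periodic in $x$. Interfaces equal $h_0$ for $t\le0$, and the other fields vanish for $t<0$.

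- For $0<\sigma<1$, $\|f\|_\sigma$ is the Hölder norm for $|z|$. For $1<\sigma<2$,
$$\|f\|_\sigma=\|f\|_\infty+\|\nabla f\|_{\sigma-1}+\sup\frac{|f(t,x)-f(s,x)|}{|t-s|^{\sigma/2}} .$$
This norm bounds $\mathsf T_zf(z')=f(z')-f(z)-\nabla f(z)\cdot(x'-x)$ by $|z-z'|^\sigma$. We write $\|f\|_{\sigma,T}$ and $C^\sigma_T$ when $T$ matters. Comparing $f$ with $f(\cdot\wedge T)$ gives, for $1<\sigma<\sigma'<2$ and $s\le1$,
$$\|f\|_{\sigma,T+s}\le\|f\|_{\sigma,T}+Cs^{(\sigma'-\sigma)/2}\|f\|_{\sigma',T+s}.\tag{2}$$

- Let $\phi$ be a smooth probability density, even in $x$ and supported in $\{t>0,\ |z|<\frac12\}$. As in [MW], set $\phi_j=2^{j(n+2)}\phi(4^jt,2^jx)$, $\psi_j=\phi_j*\phi_{j+1}*\cdots$ and $S_jf=\psi_j*f$, so that $S_j=\phi_j*S_{j+1}$. Put $\Delta_0=S_0$, $\Delta_j=S_j-S_{j-1}$ and $S_\infty={\rm Id}$. For $-1<\sigma<0$, set $\|f\|_\sigma=\sup_{j\ge0}2^{j\sigma}\|S_jf\|_\infty$.

- Given $\delta>0$, a *pair* is a couple $b=(b_1,b_2)$, handled componentwise and measured by
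$$|b|=\max\big(|b_1|,\,|b_2|,\,\delta^{-1}|b_1-b_2|\big).$$
Linear estimates hold for pairs. So do $|bc|\le2|b||c|$ and $|f(b)|\le\sup_K|f|+|b|\sup_K|f'|$, where $f$ is a pair of functions and $K$ is a convex set containing $b_1,b_2$. A proof that uses only these rules and Taylor's formula with integral remainder applies to pairs, uniformly in $\delta$. It then gives a bound and a Lipschitz estimate at once.

## 2 Moving frame setting

Fix $\beta\in(\alpha,\frac12)$ and $\gamma\in(2-\alpha,1+2\alpha)$, and set $\theta=\gamma+\alpha-2$, so that $0<\theta<3\alpha-1$.

Let $G$ and $P_t$ be the heat kernel and semigroup of $\mathbb R^d$. Let $Z^\epsilon$ solve the heat equation with source $\rho_\epsilon*\xi$ and zero initial value. Duhamel's formula reads
$$u=P_tu_0+Z^\epsilon+\ell w[h],\qquad w[h](z,y)=\int G\big(z-z',y-h(z')\big)\,\partial_th(z')\,dz'.$$
Put $U[h](z)=(P_tu_0+\ell w[h])(z,h(z))$ and $a(p)={\rm Id}-p\otimes p/W(p)^2$. The regularised problem is then
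$$\partial_th=a(\nabla h):\nabla^2h-W(\nabla h)\big(Z^\epsilon(z,h(z))+U[h]\big).\tag{3}$$
The next lemma is proved in the Appendix.

**Lemma 2.** *(a) The map $w$ is continuous from interfaces in $C_T^{1+\alpha}$ to bounded continuous functions. For pairs with $\|h\|_{1+\alpha}\le L$ and $T\le L$, we have $\|U[h]\|_\infty\le C(L)$.*

*(b) Let $B[h](t)$ depend only on $h$ up to time $t$. Assume that $B$ is bounded and Lipschitz from bounded sets of $C_T^{1+\alpha}$ to $L^\infty$, locally uniformly in $T$. Then $\partial_th=a(\nabla h):\nabla^2h+B[h]$ has a unique maximal solution with $\mathsf Dh\in L^r_{\rm loc}$ for all $r<\infty$. If its lifetime is finite, its $C^{1+\alpha}$ norm blows up.*

The difficulty in (3) is that comparing two interfaces brings in $\partial_yZ^\epsilon$, which is one derivative worse than $Z^\epsilon$. We remove this loss by letting the noise follow the interface.

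Choose smooth, real, even symbols on $\mathbb R^d$ with $\sum_{j\ge0}\chi_j^2=1$. Here $\chi_0$ is supported in a ball, and $\chi_j=\chi_1(2^{1-j}\cdot)$ in an annulus for $j\ge1$. Let $\mathsf M_j$ be the associated multipliers. Let $K_j^\epsilon(t,\cdot)$ have Fourier transform $\mathbf 1_{t>0}\,e^{-t|k|^2}\chi_j(k)\hat\rho(\epsilon k)$. Take independent white noises $\zeta_j$ on $\mathbb R_+\times\mathbb T^n\times\mathbb R$, extended periodically, with augmented filtration $(\mathcal F_t)$.

Let $\mathcal Q_j$ be the family of cells
$$Q=[t_Q,t_Q+4^{-j})\times\big(x_Q+2^{-j}[-\tfrac12,\tfrac12)^n\big),\qquad z_Q=(t_Q,x_Q)\in4^{-j}\mathbb N\times2^{-j}\mathbb Z^n,$$
and let $\bar{\mathcal Q}_j=\mathcal Q_j/\mathbb Z^n$. Sums over $Q$ run over all generations, and $j$ denotes the generation of $Q$. Set $\omega_Q(z)=1+2^j|z-z_Q|$ and
$$Z_Q^\epsilon(z,y)=\int_{Q\times\mathbb R}K_j^\epsilon(z-z',y-y')\,\zeta_j(dz'dy').$$
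This field vanishes for $t\le t_Q$. For fixed $\epsilon$, the rapid decay of $\hat\rho$ makes all the series below converge almost surely, see Section 2.3.

**Lemma 3.** *Let $c_Q$ be $\mathcal F_{t_Q}$-measurable and periodic in $Q$. Then*
$$\xi^c(f)=\sum_j\sum_{Q\in\bar{\mathcal Q}_j}\int_{Q\times\mathbb R}(\mathsf M_jf)(z,y+c_Q)\,\zeta_j(dz\,dy)$$
*is an $(\mathcal F_t)$-white noise. The solution of the heat equation with source $\rho_\epsilon*\xi^c$ is $\sum_QZ_Q^\epsilon(z,y-c_Q)$, as long as the $c_Q$ with $t_Q<t$ stay bounded. If $c^m_Q\to c_Q$ almost surely for each $Q$, then $\xi^{c^m}\to\xi^c$ in probability.*

**Proof.** Translations in $y$ preserve the $L^2$ norm. Hence $\xi^c(f\mathbf 1_{[0,t]})$ is a continuous martingale with bracket $\sum_j\|\mathsf M_jf\mathbf 1_{[0,t]}\|_{L^2}^2=\|f\mathbf 1_{[0,t]}\|^2_{L^2}$, and Lévy's theorem gives the first claim.

Taking for $f$ the periodised mollified heat kernel gives the second claim at each fixed $(z,y)$, since $Z_Q^\epsilon$ is independent of $\mathcal F_{t_Q}$. Both sides are continuous. The last claim follows from Itô's isometry and dominated convergence. ∎

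The choice $c_Q=h(z_Q)$ turns (3) into
$$\partial_th=a(\nabla h):\nabla^2h-W(\nabla h)\big(F^\epsilon[h]+U[h]\big),\qquad F^\epsilon[h](z)=\sum_QZ_Q^\epsilon\big(z,h(z)-h(z_Q)\big).\tag{4}$$
Lemma 2(b) applies to (4), and its solution is adapted. By Lemma 3 it has the law of the solution of (3). The gain is that $Z_Q^\epsilon$ now sees only an increment of $h$, of size $2^{-j}$.

### 2.1 Paracontrolled setting

For a family $Z=(Z_Q)$ and a slope $p\in\mathbb R^n$, set
$$\Xi(z,p)=\sum_QZ_Q\big(z,p\cdot(x-x_Q)\big).$$
With $\Xi^\epsilon$ built from $(Z_Q^\epsilon)$, let $\Pi^\epsilon(\cdot,p)$ vanish for $t\le0$ and solve
$$\partial_t\Pi^\epsilon-a(p):\nabla^2\Pi^\epsilon=-W(p)\,\Xi^\epsilon.\tag{5}$$

We work with couples $(Z,\Pi)=\big((Z^\eta_Q),S_k\Pi^\epsilon\big)$, where $\eta,\epsilon\in(0,1]$ and $k\le\infty$. The case $\eta=\epsilon$, $k=\infty$ suffices for part (i) of the theorem. Set
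$$\Upsilon(z,p)=-\sum_Q\partial_yZ_Q\big(z,p\cdot(x-x_Q)\big)\,\mathsf T_z\Pi(\cdot,p)(z_Q).$$

The **enhanced noise** $\widehat Z$ is the collection of the left-hand sides below. Its norm $\|\widehat Z\|_L$ is the least $N$ such that, for $t\le L$, $|p|\le L$, $m\le3$, $l,l'\le5$ and $\Theta\in\{\Xi,\mathsf D\Pi\}$,
$$|\partial_y^mZ_Q(z,y)|\le N2^{j(1-\alpha+m)}(1+2^j|y|)\,\omega_Q(z)^{-10},\tag{6}$$
$$\|\partial_p^l\Pi(\cdot,p)\|_{1+\beta}+\|\partial_p^l\Xi(\cdot,p)\|_{\alpha-1}+\|\partial_p^l\Upsilon(\cdot,p)\|_{2\alpha-1}\le N,\tag{7}$$
$$\Big|S_j\Big[\big(\partial_p^l\nabla\Pi(\cdot,p)-\partial_p^l\nabla\Pi(z,p)\big)\,\partial_p^{l'}\Theta(\cdot,p)\Big](z)\Big|\le N2^{j(1-2\alpha)}.\tag{8}$$

**Definition.** Write $q=\nabla h$ and $E_z=h-\Pi(\cdot,q(z))$. For $1+\alpha\le\sigma\le1+2\alpha$, we say that $h$ is *controlled by $\Pi$ at order $\sigma$* if
$$[h]_\sigma=\sup_{z\ne z'}\frac{|\mathsf T_zE_z(z')|+|z-z'|\,|\nabla E_z(z')-\nabla E_z(z)|}{|z-z'|^\sigma}<\infty .$$

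*Until the end of Section 2.2, all objects may be pairs. We assume $T\le L$, $\|h\|_{1+\alpha}\le L$ and $\|\widehat Z\|_L\le N$. Implicit constants depend only on $L$, $N$, the exponents and the data.* We write $\Theta(\cdot,q)$ for $z\mapsto\Theta(z,q(z))$, and $F[h]$ for the sum in (4) built from $Z$.

**Lemma 4.** *Let $M=1+[h]_\gamma$.*

*(a) If $\Theta$ is $\Xi$ or $\mathsf D\Pi$, multiplied by a smooth function of $p$, then*
$$\big|S_j\big[\Theta(\cdot,q)-\Theta(\cdot,q(z))\big](z)\big|\lesssim M2^{j(1-2\alpha)}.$$

*(b) We have $\|F[h]-\Xi(\cdot,q)\|_{2\alpha-1}\lesssim M$.*

*(c) If $\partial_th$ is locally integrable and $V[h]=\partial_th/W(q)$, then $\|F[h]\|_{\alpha-1}+\|V[h]\|_{\alpha-1}\lesssim M$.*

**Proof.** (a) Set $B_z(\cdot,p)=\big(\nabla\Pi(\cdot,p)-\nabla\Pi(z,p)\big)\cdot\partial_p\Theta(\cdot,p)$ and $\mathcal G_z=(\Theta+B_z)(\cdot,q(z))$. With $p=q(z)$ and $p'=q(z')$,
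$$\begin{aligned}\mathcal G_z-\mathcal G_{z'}={}&-\big[\Theta(\cdot,p')-\Theta(\cdot,p)-(p'-p)\cdot\partial_p\Theta(\cdot,p)\big]\\&+\big[B_{z'}(\cdot,p)-B_{z'}(\cdot,p')\big]\\&-\big(\nabla E_z(z')-\nabla E_z(z)\big)\cdot\partial_p\Theta(\cdot,p).\end{aligned}$$
Apply $S_j$ at $z'$, for $|z-z'|\le2^{-j}$. By (7) and (8), the three lines are of order
$$2^{-2j\alpha}2^{j(1-\alpha)},\qquad2^{-j\alpha}2^{j(1-2\alpha)},\qquad M2^{-j(\gamma-1)}2^{j(1-\alpha)}.$$
Each is $O(M2^{-j\theta})$. By continuity, $S_j\mathcal G_z(z)\to\Theta(z,q(z))$ locally uniformly. Lemma 10 gives $|S_j(\Theta(\cdot,q)-\mathcal G_z)(z)|\lesssim M$, and (8) bounds the contribution of $B_z$.

(b) We have $h(z)-h(z_Q)=y_Q-r_Q$, where $y_Q=q(z)\cdot(x-x_Q)$ and
$$r_Q=\mathsf T_zh(z_Q)=\mathsf T_z\Pi(\cdot,q(z))(z_Q)+\mathsf T_zE_z(z_Q).$$
Taylor's formula in $y$ gives
$$\big(F[h]-\Xi(\cdot,q)-\Upsilon(\cdot,q)\big)(z)=\sum_Q\Big\{-\mathsf T_zE_z(z_Q)\,\partial_yZ_Q(z,y_Q)+r_Q^2\int_0^1(1-s)\,\partial_y^2Z_Q(z,y_Q-sr_Q)\,ds\Big\}.$$
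Here $|y_Q|+|r_Q|\lesssim2^{-j}\omega_Q$. So (6) bounds $\partial_y^mZ_Q$ at these arguments by $2^{j(1-\alpha+m)}\omega_Q^{-8}$, for $m\le2$ and for pairs as well. We also have $|r_Q|\lesssim(2^{-j}\omega_Q)^{1+\alpha}$ and $|\mathsf T_zE_z(z_Q)|\le M(2^{-j}\omega_Q)^\gamma$.

The summand is therefore $O(M2^{-j\theta}\omega_Q^{-5})$. As $n+2\le4$, the sum is $O(M)$. Finally, Lemma 10 applied to $\mathcal G_z=\Upsilon(\cdot,q(z))$, with gain $3\alpha-1>0$, gives $\|\Upsilon(\cdot,q)\|_{2\alpha-1}\lesssim1$.

(c) The bound on $F[h]$ follows from (a) and (b). The kernel $\partial_t\psi_j$ annihilates affine functions of $x$, so $|S_j\partial_tE_z(z)|\lesssim M2^{j(2-\gamma)}$. With (a), this gives $\|\partial_th-(\partial_t\Pi)(\cdot,q)\|_{\gamma-2}\lesssim M$. Now write
$$V[h]=(W^{-1}\partial_t\Pi)(\cdot,q)+W(q)^{-1}\big(\partial_th-(\partial_t\Pi)(\cdot,q)\big),$$
and use (a) and the product estimate (15). ∎

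The rough part of $h$ is captured by the paraproduct
$$X=\sum_{j\ge0}X_j,\qquad X_j(z)=(\Delta_j\Pi)\big(z,S_jq(z)\big).$$
Since $\Pi$ has Hölder continuous derivatives $\mathsf D\Pi$, the series for $\mathsf DX$ converges uniformly.

**Lemma 5.** *We have $\|X\|_{1+\beta}\lesssim1$. For $1+\alpha\le\sigma\le1+2\alpha$,*
$$[h]_\sigma\lesssim1+\|h-X\|_\sigma,\qquad\|\mathsf DX-(\mathsf D\Pi)(\cdot,q)\|_{2\alpha-1}\lesssim1+[h]_\gamma .$$

**Proof.** By Lemma 9(b), $|\partial^m\partial_p^l\Delta_j\Pi|\lesssim2^{j(|m|-1-\beta)}$. Also $|\partial^mS_jq|\lesssim2^{j(|m|-\alpha)}$ for $m\ne0$. The chain rule gives $|\partial^mX_j|\lesssim2^{j(|m|-1-\beta)}$ for $|m|\le3$, which proves the first bound.

Write $R_z=X-\Pi(\cdot,q(z))=\sum_jR_{z,j}$, with $R_{z,j}=X_j-\Delta_j\Pi(\cdot,q(z))$. At distance at most $\lambda$ from $z$, the same bounds give
$$|\partial^mR_{z,j}|\lesssim2^{j(|m|-1-\alpha)}(\lambda+2^{-j})^\alpha .$$
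For $|z-z'|=\lambda$, the contribution of $R_{z,j}$ to
$$|\mathsf T_zR_z(z')|+\lambda\,|\nabla R_z(z')-\nabla R_z(z)|$$
is thus $O(\lambda^{1+\alpha}2^{-j\alpha})$ if $2^{-j}\le\lambda$, and $O(\lambda^22^{j(1-2\alpha)})$ otherwise. The total is $O(\lambda^{1+2\alpha})$. It is also $O(\lambda^{1+\alpha})$, by the first bound. Since $E_z=R_z+(h-X)$, the estimate on $[h]_\sigma$ follows.

The same estimate gives $|S_j\mathsf DR_z(z)|\lesssim2^{j(1-2\alpha)}$. Together with Lemma 4(a), this proves the last claim. ∎

### 2.2 Stability

We first treat the linear part of the equation.

**Lemma 6.** *Let $g\in C^{1+2\alpha}$ with $\mathsf Dg$ locally integrable, and set $f=\partial_tg-a(q):\nabla^2g$. Then*
$$\|g\|_{1+2\alpha}\lesssim\|f\|_{2\alpha-1}+\|g\|_\gamma.$$

**Proof.** Consider single functions first. Set $A=a(q)$ and $\nu=1-2\alpha<\alpha$, and let $K$ be the right-hand side. We replace $A$ by $S_jA$ and write
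$$\partial_tS_jg-S_jA:\nabla^2S_jg=S_jf+c_j,\qquad c_j=S_j(A:\nabla^2g)-S_jA:S_j\nabla^2g.$$
Estimate (15) with $\sigma=\gamma-2$, and $|A-S_jA|\lesssim2^{-j\alpha}$, give $|c_j|\lesssim K$. Each of the two terms in $c_j$ is Lipschitz for $|z|$, with constant $O(4^jK)$. Hence $\|S_jf+c_j\|_\nu\lesssim4^{j\nu}K$.

The matrices $S_jA$ are elliptic and bounded in $C^\nu$, uniformly in $j$. For such coefficients, the interior Schauder estimate [Kr, §8.11] states that
$$\|\mathsf Dv\|_\nu\lesssim\|\partial_tv-S_jA:\nabla^2v\|_\nu+\|v\|_\infty .$$
So $\|\mathsf DS_jg\|_\nu\lesssim4^{j\nu}K$. Since $S_{j-1}=\phi_{j-1}*S_j$, we get $|\mathsf D\Delta_jg|\lesssim2^{j\nu}K$. Thus $\|\mathsf Dg\|_{-\nu}\lesssim K$, and Lemma 9(b) concludes.

For pairs, apply this result to $g_1$, to $g_2$, and to $g_1-g_2$ with coefficient $A_1$. By (15), the extra source $(A_1-A_2):\nabla^2g_2$ has $C^{2\alpha-1}$ norm $O(\delta\|g_2\|_{1+2\alpha})$. ∎

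We can now prove the deterministic form of the main result. Write $\widehat Z^\epsilon$ for the enhanced noise of $\big((Z_Q^\epsilon),\Pi^\epsilon\big)$.

**Theorem 7.** *Let $h_1,h_2$ solve (4) up to time $T\le L$, for the parameters $\epsilon_1,\epsilon_2$ and possibly different mollifiers. Assume $\|h_i\|_{1+\alpha}\le L$ and $\|\widehat Z^{\epsilon_i}\|_L\le N$. Then*
$$\|h_i\|_{1+\beta}+[h_i]_{1+2\alpha}\lesssim1,\qquad\|h_1-h_2\|_{1+\beta}\lesssim\|\widehat Z^{\epsilon_1}-\widehat Z^{\epsilon_2}\|_L .\tag{9}$$

**Proof.** We may assume $L,N\ge1$. Let $\varrho$ be the last norm in (9), and take any $\delta>\varrho+\|h_1-h_2\|_{1+\alpha,T}$. The pairs $h$ and $\widehat Z$ then satisfy our standing assumptions.

Set $g=h-X$. It belongs to $C^{1+2\alpha}$, and $\|g\|_{1+\alpha}\lesssim1$. We use (4), and (5) at $p=q(z)$, to get
$$\begin{aligned}\partial_tg-a(q):\nabla^2g=b&-\big[\partial_tX-(\partial_t\Pi)(\cdot,q)\big]\\&+a(q):\big[\nabla^2X-(\nabla^2\Pi)(\cdot,q)\big]-W(q)\big[F[h]-\Xi(\cdot,q)\big].\end{aligned}$$
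Here $b=-W(q)U[h]$ for $t>0$, and $b=-a(\nabla h_0):\nabla^2h_0$ for $t<0$. By Lemma 2, $b$ is bounded.

By Lemmas 4 and 5, each bracket has $C^{2\alpha-1}$ norm $O(1+\|g\|_\gamma)$. By (15), so has the whole right-hand side. Lemma 6 gives
$$\|g\|_{1+2\alpha}\lesssim1+\|g\|_\gamma .$$
Interpolating $\|g\|_\gamma$ between $\|g\|_{1+\alpha}$ and $\|g\|_{1+2\alpha}$, we obtain $\|g\|_{1+2\alpha}\lesssim1$.

Lemma 5 now gives $\|h\|_{1+\beta}+[h]_{1+2\alpha}\lesssim1$ for the pair. This contains the first bound in (9), and also
$$\|h_1-h_2\|_{1+\beta,T}\lesssim\varrho+\|h_1-h_2\|_{1+\alpha,T}.$$
The same inequality holds at all earlier times. Insert it in (2). For some small $s$ depending on $L$ and $N$,
$$\|h_1-h_2\|_{1+\alpha,t+s}\le2\|h_1-h_2\|_{1+\alpha,t}+\varrho .$$
Iterating from $t=0$ gives the second bound. ∎

### 2.3 Enhanced noise

**Proposition 8.** *Let $\widehat Z$ and $\widehat Z'$ be the enhanced noises with parameters $(\eta,\epsilon,k)$ and $(\eta',\epsilon',k')$, built from possibly different mollifiers. Set $\varrho=\eta+\epsilon+2^{-k}+\eta'+\epsilon'+2^{-k'}$. There is $\kappa>0$ such that, for every $L$ and uniformly in the parameters,*
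$$\mathbb E\|\widehat Z\|_L\lesssim1,\qquad\mathbb E\|\widehat Z-\widehat Z'\|_L\lesssim\varrho^\kappa.$$

**Proof.** Fix $\beta<\beta_1<\beta_2<\frac12$ and $\kappa=\frac12-\beta_2$. Write $|\cdot|_2$ for the $L^2(\Omega)$ norm, and $\mathrm d$ for the parabolic distance on $\mathbb R\times\mathbb T^n$. Derivatives in $p$ of any order obey the same bounds and symmetries as the fields themselves, so we omit them.

*Step 1: one cell.* For $0<t\le L$, every $A$, and derivatives of parabolic order $m$, the kernel $K_j^\epsilon$ is bounded by $2^{j(d+m)}(1+2^j|z|+2^j|y|)^{-A}$. Itô's isometry gives
$$|\nabla_{x,y}^mZ_Q(z,y)|_2\lesssim2^{j(d/2-1+m)}\omega_Q(z)^{-A}\le2^{j(1/2+m)}\omega_Q(z)^{-A}.\tag{10}$$
An increment over $|z-z'|\le2^{-j}$ obeys the same bound with an extra factor $2^j|z-z'|$. We call such a bound *Lipschitz*.

For $Q\in\bar{\mathcal Q}_j$, let $\Xi_Q$ be the part of $\Xi$ coming from $Q$ and its periodic copies, and let $\Pi_Q$ solve (5) with this source. Different $Q$ give independent fields. Set $\bar\omega_Q=1+2^j\mathrm d(\cdot,z_Q)$. Then $\nabla^m\Xi_Q$ satisfies (10) with $\bar\omega_Q$ in place of $\omega_Q$, and
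$$|\nabla^m\Pi_Q|_2\lesssim2^{j(m-3/2)}\,\bar\omega_Q^{-n-m}.\tag{11}$$
To see this, note that $\nabla^m$ of the periodic kernel of $\partial_t-a(p):\nabla^2$ is $O(\mathrm d^{-n-m})$. Cut this kernel smoothly at distance $r=c\,2^{-j}\bar\omega_Q(z)$, with $c$ small. On the near part, put the derivatives on $\Xi_Q$, which gives $r^22^{j(1/2+m)}\bar\omega_Q^{-A}$. On the far part, put them on the kernel, which gives $r^{-n-m}2^{j/2}2^{-j(n+2)}$. By (5), the bounds (11) are Lipschitz.

In particular, for $\Theta\in\{\Xi,\mathsf D\Pi\}$,
$$\begin{gathered}|\nabla^m_{x,y}Z_Q|_2\lesssim2^{j(1-\beta_2+m)}\omega_Q^{-A},\\|\nabla\Pi_Q|_2\lesssim2^{-j\beta_2}\bar\omega_Q^{-n-1},\qquad|\Theta_Q|_2\lesssim2^{j(1-\beta_2)}\bar\omega_Q^{-n-3/2}.\end{gathered}\tag{12}$$
These bounds survive the application of $S_k$, because $S_k\bar\omega_Q^{-\mu}\lesssim\bar\omega_Q^{-\mu}$ for $0<\mu<n+2$.

Changing the mollifier or its scale gains a factor $\min(1,2^j\varrho)$ in (10) and (11). Applying $S_k-{\rm Id}$ gains $\min(1,2^{j-k})$, by the Lipschitz property. So *(12) also holds for the differences of primed and unprimed fields, divided by $\varrho^\kappa$*. All the terms of $\widehat Z$ are linear or bilinear in these fields. It therefore suffices to bound them using only (12) and the symmetries of Step 4, which the differences share.

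*Step 2: suprema.* On each box of size $2^{-j}$ in $(z,y)$, Kolmogorov's criterion and the Lipschitz property bound all moments of $\sup|\partial_y^mZ_Q|$ as in (12). Insert the weights of (6), and sum $r$-th powers over the boxes and over $Q\in\bar{\mathcal Q}_j$, $j\ge0$. The sum is finite for large $r$, which proves (6). For fixed $\epsilon$, all bounds carry an extra factor $C_\epsilon2^{-jA}$. This justifies the convergence and regularity of the series used above.

The other quantities are fields $Y_i(z,p)$ at scale $2^{-i}$, lying in the Wiener chaoses of order at most 2. Their increments in $(z,p)$ are Hölder in $L^2$, with constants polynomial in $2^i$. This follows from the bounds below and from $S_i=\phi_i*S_{i+1}$. Hypercontractivity and Kolmogorov's criterion, on polynomially many small balls, then bound all moments of $\sup|Y_i|$ by $\sup|Y_i|_2$, up to an arbitrarily small power of $2^i$. So only pointwise $L^2$ bounds remain to be proved.

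*Step 3: linear terms.* One of $\bar\omega_Q(z),\bar\omega_Q(z')$ is at least $\frac12(1+2^j\mathrm d(z,z'))$. Independence and (12) give
$$|\mathbb E\,\Theta(z)\Theta(z')|\lesssim\sum_j2^{2j(1-\beta_2)}\big(1+2^j\mathrm d(z,z')\big)^{-3/2}\lesssim\mathrm d(z,z')^{-2(1-\beta_2)}.\tag{13}$$
Hence $|S_i\Theta|_2\lesssim2^{i(1-\beta_2)}$. By Lemma 9(b), and since $\Pi$ vanishes for $t\le0$, all moments of $\|\Xi\|_{\beta_1-1}$ and $\|\Pi\|_{1+\beta_1}$ are bounded.

*Step 4: bilinear terms.* For centred jointly Gaussian fields $f,g$ and a positive measure $\mu$, the Wiener isometry gives
$${\rm Var}\int fg\,d\mu\le2\iint|\mathbb Ef(s)f(s')|\,|\mathbb Eg(s)g(s')|\,d\mu(s)\,d\mu(s').\tag{14}$$

The means are controlled by symmetry. The law of $\zeta_j$ is invariant under translations by $2^{-j}\mathbb Z^n$ and under $(x,y)\mapsto(-x,-y)$. The reflection preserves $K_j^\epsilon$, the family $\mathcal Q_j$ and the slope $p$. Let a subscript $j$ denote the part of a field built from $\zeta_j$, and put $Y_Q(z)=\partial_yZ_Q(z,p\cdot(x-x_Q))$. The reflection replaces $x$ by $-x$ in $\Pi_j$ and $\Theta_j$. It does the same to $\nabla\Pi_j$ with a change of sign, and it sends $Y_Q(t,x)$ to $-Y_{-Q}(t,-x)$. So the functions
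$$m_j=\mathbb E[\nabla\Pi_j\,\Theta_j],\qquad m_j'(z)=\sum_{Q\in\mathcal Q_j}\mathbb E\big[Y_Q(z)\,\mathsf T_z\Pi(z_Q)\big]$$
are odd and $2^{-j}$-periodic in $x$. They have zero mean over each period. By (12) and Step 3 they are $O(2^{j(1-2\beta_1)})$. Hence
$$|S_im_j|+|S_im_j'|\lesssim2^{j(1-2\beta_1)}\min(1,2^{i-j}),$$
and the sum over $j$ is $O(2^{i(1-2\beta_1)})$. This is why no counterterm appears.

Consider the term in (8), at scale $2^{-i}$. Its mean is
$$\sum_j\big(S_im_j(z)-\mathbb E[\nabla\Pi_j(z)\,S_i\Theta_j(z)]\big).$$
The second summand is $O\big(2^{-j\beta_2}2^{\min(i,j)(1-\beta_2)}\big)$, so the mean is $O(2^{i(1-2\beta_1)})$. By (13), (14) and $|\nabla\Pi(z')-\nabla\Pi(z)|_2\lesssim|z-z'|^{\beta_1}$, the variance is $O(2^{2i(1-2\beta_1)})$.

The mean of $S_i\Upsilon$ is $-\sum_jS_im_j'$. For its variance, use (14) with
$$|Y_Q|_2\,|\mathsf T_z\Pi(z_Q)|_2\lesssim2^{j(1-2\beta_1)}\omega_Q^{-A}.$$
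The fields $Y_Q$ and $Y_{Q'}$ are independent unless $Q'\in Q+\mathbb Z^n$. As in (13), we get
$${\rm Var}\,S_i\Upsilon(z)\lesssim\iint\psi_i(z-z')\,\psi_i(z-z'')\,\mathrm d(z',z'')^{-2(1-2\beta_1)}\,dz'dz''\lesssim2^{2i(1-2\beta_1)}.$$
Since $\beta_1>\beta>\alpha$, Step 2 now gives (7) and (8). ∎

### 2.4 Passage to the limit

*Construction.* Take $\epsilon_m\le2^{-m}$. By Proposition 8, the sequence $\widehat Z^{\epsilon_m}$ is almost surely Cauchy, for every $L$. Let $h^m$ be the corresponding solution of (4), with infinite norm beyond its lifetime. By (9) and (2), the functions $T\mapsto\|h^m\|_{1+\alpha,T}$ are equicontinuous as long as they and $T$ stay below a given level. Hence
$$\tau=\sup\big\{T:\liminf_m\|h^m\|_{1+\alpha,T}<\infty\big\}>0.$$

Let $T<\tau$, so that $\|h^m\|_{1+\alpha,T}\le L$ along a subsequence, for some $L\ge T$. Take $m$ large. Compare $h^m$ with a late term of the subsequence, up to the first time the norm of $h^m$ reaches $L+1$. By (9), this time exceeds $T$. So (9) shows that $(h^m)$ is Cauchy in $C_T^{1+\beta}$.

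The limit $h$ is adapted. By equicontinuity, its $C^{1+\alpha}$ norm blows up at $\tau$ if $\tau<\infty$. Interlacing two sequences shows that $(h,\tau)$ depends neither on the sequence nor on the mollifier.

Set $\xi=\xi^c$, with $c_Q=h(z_Q)\mathbf 1_{t_Q<\tau}$. Let $Z^0$ solve the heat equation with source $\xi$ and zero initial value, and set $u=P_tu_0+Z^0+\ell w[h]$.

*Proof of (i).* The map $L\mapsto\tau_L(h)$ is nondecreasing. It is therefore almost surely continuous at each $L$ outside a countable set. For such $L$ we have $\tau_L(h^m)\to\tau_L(h)$, and the stopped paths converge in $C_L^{1+\alpha}$ by (2).

Set $c_Q^m=h^m(t_Q\wedge\tau_L(h^m),x_Q)$. By Lemma 3, $h^m$ solves (3) with the white noise $\xi^{c^m}$ up to time $\tau_L(h^m)$. By uniqueness in Lemma 2, the triple
$$\big(\xi^{c^m},\ \tau_L(h^m),\ h^m(\cdot\wedge\tau_L(h^m))\big)$$
has the law of the left-hand side of (i), for $\epsilon=\epsilon_m$.

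By Lemma 3 this triple converges in probability. The limit noise agrees with $\xi$ up to time $\tau_L(h)$. After that time, each of the two is a white noise independent of $\mathcal F_{\tau_L(h)}$. So the limit has the announced law. Every sequence tending to 0 has a subsequence with $\epsilon_m\le2^{-m}$, and (i) follows.

*Proof of (ii).* By Lemma 2, $w[h^m]\to w[h]$ uniformly, which gives the first equation of (1). Work now up to time $T=\tau_L(h)$. By Theorem 7 and Lemma 11, for large $m$ and all $k\le\infty$, the function $S_kh^m$ is controlled by $S_k\Pi^{\epsilon_m}$ at order $1+2\alpha$. The constants are bounded independently of $m$ and $k$.

Take two triples $(\eta,m,k)$ and $(\eta',m',k')$, and let both tend to $(0,\infty,\infty)$. The following three distances tend to 0 in probability:

- the distance between the enhanced noises, by Proposition 8;
- $\|S_kh^m-S_{k'}h^{m'}\|_{1+\alpha}$, by (9);
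- the distance between the remainders $E_z$, measured at order $\gamma$.

For the third, the first two control the distance at order $1+\alpha$, and we interpolate with the bound at order $1+2\alpha$.

Apply Lemma 4(c) to pairs, with $\delta$ the sum of the three distances. It shows that $V[S_kh^m]$ and $F^\eta[h^m]$ are Cauchy in probability in $C_T^{\alpha-1}$, the values $k=\infty$ and $\eta=\epsilon_m$ being allowed. For fixed finite $k$ and fixed $\eta$, they converge uniformly to $V[S_kh]$ and $F^\eta[h]$ as $m\to\infty$. Hence
$$\lim_kV[S_kh]=\lim_mV[h^m],\qquad\lim_\eta F^\eta[h]=\lim_mF^{\epsilon_m}[h^m].$$

By Lemma 3, $F^\eta[h](z)=(\rho_\eta*Z^0)(z,h(z))$. Since $u-Z^0$ is continuous, the trace exists and
$$u|_\Gamma=\lim_\eta F^\eta[h]+U[h].$$
It remains to let $m\to\infty$ in (4), written as
$$V[h^m]=\nabla\cdot\big(\nabla h^m/W(\nabla h^m)\big)-F^{\epsilon_m}[h^m]-U[h^m].$$
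This gives $V=H-u|_\Gamma$. ∎

## A Elementary tools

The first lemma collects standard facts on Hölder spaces.

**Lemma 9.** *(a) Let $-1<\sigma<0$. Let $\varphi$ be supported in $\{t'\le t,\ |z'-z|\lesssim2^{-j}\}$, bounded by $2^{j(n+2)}$, and Lipschitz for $|z|$ with constant $2^{j(n+3)}$. Then $|\langle f,\varphi\rangle|\lesssim2^{-j\sigma}\|f\|_\sigma$.*

*(b) Let $1<\sigma<2$. Then $\|f\|_\sigma\simeq\|S_0f\|_\infty+\sum_{\mathsf D}\|\mathsf Df\|_{\sigma-2}$, and $|\partial^m\Delta_jf|\lesssim2^{j(|m|-\sigma)}\|f\|_\sigma$. Any series whose terms obey these bounds for $|m|\le3$ belongs to $C^\sigma$.*

**Proof.** (a) Write $f=S_jf+\sum_{i\ge j}(S_{i+1}f-\phi_i*S_{i+1}f)$, and move $\phi_i$ onto $\varphi$. The $i$-th term is $O(2^{-i\sigma}2^{j-i}\|f\|_\sigma)$. This series also defines the pairing when $f$ is a distribution.

(b) The kernels $\mathsf D\psi_j$ annihilate affine functions of $x$, so $\|\mathsf Df\|_{\sigma-2}\lesssim\|f\|_\sigma$. Conversely,
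$$\Delta_{j+1}f=\phi_{j+1}*\big(S_{j+2}f-\phi_j*S_{j+2}f\big).$$
As $\phi$ is even in $x$, the bracket is $O\big(4^{-j}\sum_{\mathsf D}\|\mathsf DS_{j+2}f\|_\infty\big)$. This gives the bounds on $\partial^m\Delta_jf$. For the last claim, estimate increments at distance $\lambda$ by the sup norms when $2^{-j}\le\lambda$, and by Taylor's formula otherwise. ∎

The next result is a form of Hairer's reconstruction theorem [H]. Its proof is that of [OW, MW].

**Lemma 10.** *Let $\vartheta>0$. Suppose that $|S_j(\mathcal G_z-\mathcal G_{z'})(z')|\le M2^{-j\vartheta}$ whenever $|z-z'|\le2^{-j}$, and that $f_j(z)=S_j\mathcal G_z(z)$ converges to $f$ in $L^1_{\rm loc}$. Then $|S_j(f-\mathcal G_z)(z)|\lesssim M2^{-j\vartheta}$.*

**Proof.** We have
$$f_i(z)-\phi_i*f_{i+1}(z)=\int\phi_i(z-z')\,S_{i+1}(\mathcal G_z-\mathcal G_{z'})(z')\,dz'=O(M2^{-i\vartheta}).$$
The functions $\phi_j*\cdots*\phi_{i-1}*f_i$ start from $f_j$ at $i=j$ and tend to $S_jf$. Sum their increments. ∎

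Taking $\mathcal G_z=b(z)f$ gives, for $-\alpha<\sigma<0$ and locally integrable $f$,
$$|S_j(bf)-b\,S_jf|\lesssim2^{-j(\alpha+\sigma)}\|b\|_\alpha\|f\|_\sigma,\qquad\|bf\|_\sigma\lesssim\|b\|_\alpha\|f\|_\sigma.\tag{15}$$

**Lemma 11.** *Assume that $\|h\|_{1+\alpha}$, $[h]_{1+2\alpha}$ and the norms of $\Pi$ in (7) are bounded. Then $S_kh$ is controlled by $S_k\Pi$ at order $1+2\alpha$, uniformly in $k$.*

**Proof.** Let $\lambda=2^{-k}$ and $f=h-\Pi(\cdot,S_kq(z))$. Since $|S_kq-q|\lesssim\lambda^\alpha$,
$$|\mathsf T_zf(z')|\lesssim(\lambda+|z-z'|)^{1+2\alpha},\qquad|\nabla f(z')-\nabla f(z)|\lesssim(\lambda+|z-z'|)^{2\alpha}.$$
The remainder to be estimated is $S_kf$, and it differs from $S_k\mathsf T_zf$ by an affine function of $x$. The required bound follows directly when $|z-z'|>\lambda$. When $|z-z'|\le\lambda$, use Taylor's formula and $|\partial^mS_k\mathsf T_zf|\lesssim\lambda^{1+2\alpha-|m|}$. ∎

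**Proof of Lemma 2.** (a) Split $G$ smoothly into dyadic pieces supported where $|z-z'|\simeq2^{-i}$. There, derivatives of $G$ of parabolic order $m$ are $O(2^{i(d+m)})$, uniformly in $y$. The function $h$ is Lipschitz for $|z|$, and $d=n+1$. As a function of $z'$, each piece of $G(z-z',y-h(z'))$ is therefore $2^{-i}$ times a test function as in Lemma 9(a).

Since $\|\partial_th\|_{\alpha-1}\lesssim L$, this piece contributes $O(2^{-i\alpha})$. The region $|z-z'|\gtrsim1$ is a sum of unit test functions with Gaussian weights. Each term is continuous in $(z,y,h)$, and the series converges uniformly.

When $y=h(z)$, the pair $h(z)-h(z')$ has size $O(2^{-i})$, so the same bounds hold for pairs. The term $P_tu_0$ is bounded and Lipschitz in $y$.

(b) We use the $L^r$ theory [LSU, Ch. IV, §9]. For a uniformly continuous, uniformly elliptic $A$, the equation $\partial_tv-A:\nabla^2v=f$ with zero initial value has a unique solution with $\|\mathsf Dv\|_{L^r}\lesssim\|f\|_{L^r}$. For large $r$, this controls $\|v\|_{1+2\alpha}$.

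Let $\Phi(h)$ solve $\partial_tv=a(\nabla h):\nabla^2v+B[h]$ with $v(0)=h_0$. Apply the estimate to $v-h_0$ and to differences. It shows that $\Phi$ is bounded and Lipschitz from bounded sets of $C^{1+\alpha}$ to $C^{1+2\alpha}$.

Given a solution up to time $T$ with norm at most $L$, consider its extensions to time $T+s$ that lie within distance 1 of $h(\cdot\wedge T)$. By (2), $\Phi$ is a contraction of this set. The admissible $s$ depends only on $B$ and on upper bounds for $L$ and $T$. Existence, uniqueness and the blow-up criterion follow. ∎
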